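\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\KL}{D_{\mathsf{KL}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\normal}{\mathcal{N}}
\newcommand{\rmd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{\bf Fundamental limits of detection against a product null}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of testing an arbitrary distribution against a product measure. Suppose that the projection of the likelihood ratio on functions of degree at most $D$ has bounded norm, and that the Kullback--Leibler divergence is $o(D)$. We prove that, after any fixed amount of independent noise, the two laws are contiguous and the likelihood ratio is close in $L^1$ to its projection of bounded degree. No structure is required of the alternative. Thus low-degree predictions are exact, even for tests of unlimited complexity, unless the likelihood ratio is exponentially large in the degree. As a consequence we determine the region of contiguity, the limiting Gaussian law of the log-likelihood ratio and the error of the optimal test in a class of mean-field models. It includes low-rank matrices and tensors, block models with diverging degree, and multi-index models with bounded links. The proof rests on a complex extension of the noise operator that contracts $L^4$.
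\end{abstract}

\section{Introduction}

Whether a weak signal can be detected in high-dimensional noise is decided by the likelihood ratio (LR) between the planted and null models. For the spiked Wigner model with a bounded i.i.d.\ prior, \citet{EKJ} gave a complete description. The log-LR is asymptotically normal up to the \emph{reconstruction threshold}, where the free energy becomes positive, and it is of the order of the dimension beyond. This threshold can lie strictly below the spectral one. Second-moment arguments, even carefully conditioned ones \citep{Banks,Perry}, had not reached it in general.

Their theorem goes from a coarse statement to a fine one. The free energy says that the Kullback--Leibler (KL) divergence is $o(N)$, whereas contiguity concerns the log-LR at order one. This step has been taken one family of models at a time. \citet{EKJ} use Guerra's interpolation and the cavity method. For rectangular matrices, \citet{EJ} obtained a part of the expected region and conjectured the rest. \citet{CEJKK} treated sparse factor graphs satisfying a convexity condition. \citet{MSS} removed that condition by truncating the LR on the overlap of two posterior samples, and asked whether weak recovery and detection are equivalent in general.

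A separate literature studies the projection $L^{\le D}$ of the LR on functions of degree at most $D$ \citep{Hopkins,KWB}. Its norm can often be bounded by a short calculation. A bounded norm is read as evidence of computational hardness, although there are counterexamples \citep{BHJK,Mao}. By itself it says nothing about unrestricted tests.

We show that these two kinds of information together settle the statistical problem, for any alternative and any product null. The statement is
\[
\|L^{\le D}\|_2=O(1)\quad\text{and}\quad \KL=o(D)
\qquad\Longrightarrow\qquad
\widetilde L\approx \widetilde L^{\le d}\ \text{ in } L^1 ,
\]
where $\widetilde L$ is the LR after a small amount of noise and $d$ is a large constant. In the usual models, adding noise only lowers the signal strength. The implication then turns a vanishing free energy into contiguity, and it identifies the optimal test. Read in the other direction, it explains why hard phases begin with a jump. If detection is possible but hard at degree $D$, then the KL divergence is at least of order $D$.

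Three further results are close to ours. \citet{HKKLMT} deduce statistical indistinguishability from low-degree bounds for permutation-invariant laws on Boolean vectors, and prove related results for symmetric statistics in Gaussian space. \citet{NR} and \citet{NW} show that an efficient test which beats the low-degree prediction can be amplified by applying noise to its high-degree part. This idea is also at work here. The general theorem of \citet{NW} concerns Gaussian models and assumes a comparison of planted and null norms together with an expansion property. We need neither, because we approximate tests in $L^4$ instead of $L^2$. Our results are statistical: we do not prove that any hard phase is computationally hard.

Section~\ref{sec:setup} gives the definitions and Section~\ref{sec:results} the results. Sections~\ref{sec:approx} and~\ref{sec:complex} prove the general theorem. Sections~\ref{sec:overlap} and~\ref{sec:clt} treat mean-field models, and Section~\ref{sec:sharp} shows that the hypotheses are needed.

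\section{The LR, the noise and the reconstruction threshold}\label{sec:setup}

\subsection{The LR and its low-degree part}

Let $\Q$ be the null law, let $\P\ll\Q$, and put $L=\rmd\P/\rmd\Q$. Norms and inner products of functions are taken under the null. We work in either of two settings.

In the \emph{product setting}, $\Q=q_1\otimes\dots\otimes q_M$ is a product of arbitrary probability measures on standard Borel spaces. Let $E_j$ integrate out the $j$th coordinate, and define the Efron--Stein projections
\[
\Pi_k=\sum_{|J|=k}\ \prod_{j\in J}(I-E_j)\prod_{j\notin J}E_j .
\]
A function has degree at most $k$ if it is a sum of functions of at most $k$ coordinates each. On the discrete cube this is the usual polynomial degree.

In the \emph{Gaussian setting}, $\Q=\normal(0,I_M)$ and $\P$ has moments of all orders. Degree means polynomial degree, and $\Pi_k$ is the projection on Hermite polynomials of degree $k$.

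In both cases we write $L^{\le D}=\sum_{k\le D}\Pi_kL$. Then
\begin{equation}\label{eq:pair}
\E_\P\, s=\langle L^{\le D},s\rangle
\end{equation}
for every bounded function (respectively, every polynomial) $s$ of degree at most $D$.

\subsection{The noise}

Fix $0<\varrho<1$. In the product setting, a \emph{$\varrho$-noise} passes the coordinates independently through Markov kernels $\T_j$ of maximal correlation at most $\varrho$. That is, with $\tilde q_j=q_j\T_j$,
\[
\|\T_jh\|_{L^2(q_j)}\le\varrho\,\|h\|_{L^2(\tilde q_j)}\qquad\text{whenever }\textstyle\int h\,\rmd\tilde q_j=0 .
\]
Two examples are resampling a coordinate from $q_j$ with probability $1-\varrho$, and erasing it with probability $1-\varrho^2$. In the Gaussian setting the $\varrho$-noise is $\widetilde Y=\varrho Y+\sqrt{1-\varrho^2}\,Z$, with $Z\sim\normal(0,I_M)$ independent of $Y$.

We write $\T h(Y)=\E[h(\widetilde Y)\mid Y]$. Let $\widetilde\P$ and $\widetilde\Q$ be the laws of $\widetilde Y$, and let $\widetilde L=\T^*L$ be their LR. In each coordinate the adjoint $\T^*$ preserves constants and means. Hence
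\begin{equation}\label{eq:commute}
\Pi_k\widetilde L=\T^*\Pi_kL,\qquad \|\Pi_k\widetilde L\|_2\le\varrho^k\|\Pi_kL\|_2 .
\end{equation}

\subsection{The reconstruction threshold}\label{sec:models}

The general theorem uses nothing beyond the above. For the applications, let $x$ be a hidden signal drawn from a prior, and let $\P_\lambda$ be the law of the data at signal strength $\lambda$. Everything may depend on a size parameter $N$. We consider three kinds of observations, each with an \emph{overlap} $\Lambda(x,x')$.
\begin{itemize}
\item[(G)] $Y=\sqrt\lambda\,X(x)+Z$, with $Z$ standard Gaussian. Here $\Lambda=\lambda\langle X(x),X(x')\rangle$.
\item[(S)] There are $n=\lfloor\lambda N\rfloor$ independent samples with density $\ell_x$ with respect to $q$, and $\Q=q^{\otimes n}$. Here $\Lambda=n\langle\ell_x-1,\ell_{x'}-1\rangle$.
\item[(B)] The coordinates are independent, with densities $1+\sqrt\lambda\,\phi_{x,j}$ with respect to $q_j$. Here $\Lambda=\lambda\sum_j\langle\phi_{x,j},\phi_{x',j}\rangle$, and $\lambda$ is restricted to values for which these are probability densities when $N$ is large.
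\end{itemize}
In each case a smaller $\lambda$ can be simulated from a larger one. So $\KL(\P_\lambda,\Q)$ is nondecreasing in $\lambda$, and we define the reconstruction threshold
\[
\lambda_c=\sup\{\lambda:\ \KL(\P_\lambda,\Q)=o(N)\}.
\]
In case (G), the derivative of $\KL$ in $\lambda$ is $\frac12\E|\E[X\mid Y]|^2$ \citep{GSV}, so $\lambda_c$ is where estimation of the signal starts. In case (S), the increment of $\KL$ is the expected divergence from $q$ of the predictive law of one more sample. Replica-symmetric formulas give $\lambda_c$ in many models \citep{LM,Miolane,BKMMZ}. We will not use them.

We call the model \emph{mean-field} if $x=(x_1,\dots,x_N)$ has independent coordinates and the following holds. There is a vector of fixed dimension
\[
R=R(x,x')=\frac1N\sum_{i=1}^N\Gamma_i(x_i,x_i'),
\]
whose summands are uniformly bounded, have mean zero in each argument when the other is fixed, and satisfy $N^{-1}\sum_i\mathrm{Cov}(\Gamma_i)\to I$. There are also a fixed symmetric matrix $B$ and a number $b$ such that, for each $\lambda$:
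\begin{itemize}
\item[(M1)] $|\Lambda|\le KN$ for a constant $K$.
\item[(M2)] For every $\eta>0$, two independent draws from the prior satisfy
\[
\Big|\Lambda-\frac{\lambda N}2\langle R,BR\rangle+\lambda b\Big|\le\eta\,(N|R|^2+1)
\]
outside an event of probability exponentially small in $N$.
\end{itemize}
These conditions only describe the overlap of two nearly orthogonal signals. We put
\[
\lambda_s=1/\|B\|_{\rm op},\qquad \lambda_*=\min(\lambda_c,\lambda_s),
\]
and call $\lambda_s$ the spectral threshold. For the spiked Wigner model, $\lambda_c\le\lambda_s$ \citep[Lemma 1]{EKJ}. We expect this inequality to be general, but we neither prove nor assume it.

In the examples the $x_i\in\R^m$ are i.i.d., bounded and centered, with identity covariance, and $R=N^{-1}\sum_ix_ix_i'^{\top}$ unless stated otherwise. Conditions (M1) and (M2) are checked in Section~\ref{sec:overlap}.

\begin{example}[Low-rank matrices and tensors]\label{ex:matrix}
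Fix a symmetric $m\times m$ matrix $\Theta$, and observe $\sqrt{\lambda/N}\,x_i^\top\Theta x_j+Z_{ij}$ for $i<j$. Then $BR=\Theta R\Theta$ and $b=\frac12(\tr\Theta)^2$. The spiked Wigner model is the case $m=1$, $\Theta=1$.

The rectangular model $\sqrt{\lambda/N}\,uv^\top+Z$, of size $aN\times(1-a)N$ and with bounded standardized i.i.d.\ entries in $u$ and in $v$, is also mean-field. Here $R$ consists of the two normalized inner products, $B$ has eigenvalues $\pm\sqrt{a(1-a)}$, and $b=0$. For the spiked tensor $\sqrt{\lambda/N^{k-1}}\,x^{\otimes k}+Z$, with $m=1$ and $k\ge3$, we have $B=0$ and $b=0$.
\end{example}

\begin{example}[Block models]\label{ex:graph}
Join $i$ and $j$ with probability $p+\sqrt{\lambda p(1-p)/N}\,x_i^\top\Theta x_j$, and let $\Q=G(N,p)$, where $p=p_N$. This is of kind (B), with the same $B$ and $b$ as the symmetric matrix above. Every block model with finitely many communities and equal expected degrees has this form.
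\end{example}

\begin{example}[Multi-index models]\label{ex:index}
Under $q$, a sample is a pair $(a,t)$ of a vector $a\sim\normal(0,I_N)$ and an independent label $t$. View $x$ as an $N\times m$ matrix, and let $U_x=x(x^\top x)^{-1/2}$, or any orthonormal frame if $x^\top x$ is singular. Put $\ell_x(a,t)=f(U_x^\top a,t)$. We assume that $f\ge0$ is bounded and that, for $g\sim\normal(0,I_m)$ and every $t$,
\[
\E_gf(g,t)=1,\qquad \E_g[g\,f(g,t)]=0 .
\]
Then $BR=\E_t[H(t)RH(t)]$, where $H(t)=\E_g[(gg^\top-I)f(g,t)]$, and $b=0$. This covers classification with finitely many labels and an even link, planted symmetric perceptrons, and non-Gaussian component analysis with a centered hidden law of bounded density ratio.
\end{example}

\section{The LR below the reconstruction threshold}\label{sec:results}

Our main result is an inequality whose constants depend only on the amount of noise.

\begin{theorem}\label{thm:main}
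For every $0<\varrho<1$ there are $c,C>0$ such that the following holds in both settings, for every $\varrho$-noise, every $\P\ll\Q$ and every integer $D\ge1$. Let
\[
A=\|L^{\le D}\|_2,\qquad \epsilon=\P\big(L>e^{cD}\big),
\]
and suppose that $A<\infty$. Then for every integer $0\le d\le D$ and every event $F$,
\begin{align}
\big\|\widetilde L-\widetilde L^{\le d}\big\|_1&\le C\big(\sqrt{A\epsilon}+Ae^{-cd}\big),\label{eq:main1}\\
\widetilde\P(F)&\le\epsilon+C\sqrt A\;\widetilde\Q(F)^{1/4}.\label{eq:main2}
\end{align}
\end{theorem}

Taking $F=\{\widetilde L\ge e^t\}$ in \eqref{eq:main2} gives
\[
\widetilde\P(\log\widetilde L\ge t)\le\P(\log L>cD)+C\sqrt A\,e^{-t/4}.
\]
So there is a gap. Apart from the mass on which the log-LR was already of order $D$, the noisy log-LR is at most of order $1+\log A$.

Since $\E_\P(\log L)_+\le\KL(\P,\Q)+1$, Markov's inequality gives $\epsilon\le(\KL(\P,\Q)+1)/(cD)$. We obtain the following.

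\begin{corollary}\label{cor:general}
Consider a sequence of problems with $\varrho$ fixed, $D\to\infty$, $\|L^{\le D}\|_2=O(1)$ and $\KL(\P,\Q)=o(D)$. Then $\widetilde\P$ is contiguous to $\widetilde\Q$, and
\[
\lim_{d\to\infty}\ \limsup_{N\to\infty}\ \big\|\widetilde L-\widetilde L^{\le d}\big\|_1=0 .
\]
If moreover $\|L^{\le D}\|_2\to1$, then the total variation distance between $\widetilde\P$ and $\widetilde\Q$ tends to zero.
\end{corollary}

The last claim uses $\|\widetilde L^{\le d}-1\|_2^2\le A^2-1$. For instance, a $D$-wise independent law on $\{0,1\}^M$ with Shannon entropy $M-o(D)$ bits becomes asymptotically uniform when each bit is flipped with any fixed probability in $(0,1/2]$. Under a bound on the maximum of $L$, this would follow at once from Parseval's identity. The difficulty is that a KL bound leaves $L$ uncontrolled on a set of small planted probability, and that such a set can dominate every moment.

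\subsection{Limits of strong and weak detection}

For the models of Section~\ref{sec:models}, the noise can be absorbed in $\lambda$. The next statement holds for an arbitrary prior.

\begin{corollary}\label{cor:mixture}
Consider a model of kind {\rm(G)}, {\rm(S)} or {\rm(B)} and fix $0<\lambda<\lambda'$. Suppose that for some $D\to\infty$, at strength $\lambda'$,
\begin{equation}\label{eq:hyp}
\sum_{k\le D}\frac{\E|\Lambda(x,x')|^k}{k!}=O(1)\qquad\text{and}\qquad\KL(\P_{\lambda'},\Q)=o(D),
\end{equation}
where $x,x'$ are independent draws from the prior. Then at strength $\lambda$, $\P_\lambda$ is contiguous to $\Q$ and
\begin{equation}\label{eq:L1}
\lim_{d\to\infty}\ \limsup_{N\to\infty}\ \|L-L^{\le d}\|_1=0 .
\end{equation}
\end{corollary}

In case (G) we have $\KL(\P_{\lambda'},\Q)\le\frac{\lambda'}2\E|\E[X\mid Y]|^2$. So if the first condition in \eqref{eq:hyp} holds and strong detection is possible at $\lambda$, then at $\lambda'$ the posterior mean has expected squared norm at least of order $D$, along a subsequence. In this sense detection in a low-degree hard regime always comes with estimation.

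\begin{theorem}\label{thm:threshold}
Consider a mean-field model. If $\lambda<\lambda_*$, then $\P_\lambda$ is contiguous to $\Q$ and \eqref{eq:L1} holds. If $\lambda>\lambda_c$, then there is $\eta>0$ such that $\P_\lambda(\log L\ge\eta N)\ge\eta$ along a subsequence, and contiguity fails.
\end{theorem}

Let $\mathsf{err}^*(\lambda)$ be the smallest possible sum of the two error probabilities. The test that rejects when $L^{\le d}>1$ has error at most $\mathsf{err}^*(\lambda)+\|L-L^{\le d}\|_1$. Below $\lambda_*$, tests of bounded degree therefore come arbitrarily close to the optimum. When each observation is weak, the limit can be computed.

\begin{theorem}\label{thm:clt}
Consider a mean-field model of kind {\rm(G)}, or Example~\ref{ex:graph} with $Np(1-p)\to\infty$, or Example~\ref{ex:index}. For every $\lambda<\lambda_*$,
\[
\log L\ \rightsquigarrow\ \normal\big(\pm\sigma^2/2,\ \sigma^2\big),\qquad
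\sigma^2=-\tfrac12\log\det(I-\lambda B)-\lambda b-\lambda^2v,
\]
with the plus sign under $\P_\lambda$ and the minus sign under $\Q$. Here $v=\frac14(\tr\Theta^2)^2$ in Example~\ref{ex:graph}, and $v=0$ otherwise. The two laws are mutually contiguous, and
\[
\mathsf{err}^*(\lambda)\longrightarrow\mathsf{erfc}\big(\sigma/\sqrt8\big).
\]
For every $\lambda>\lambda_*$, $\P_\lambda$ is not contiguous to $\Q$.
\end{theorem}

For the spiked Wigner model, $\sigma^2=\frac12(-\log(1-\lambda)-\lambda)$, and we recover the limit law of \citet{EKJ}, and with it that of \citet{ALR}. For rectangular matrices, the limit law of \citet{EJ} extends to all $\lambda<\lambda_*$. For block models with diverging degree, the theorem extends the result of \citet{Banerjee} from two communities to any number. Bounded degrees are covered by Theorem~\ref{thm:threshold}, a case already known from \citet{MSS}. Lognormal limits for symmetric perceptrons were proved by \citet{ALS}, and recently up to criticality by \citet{DGHL}. In Example~\ref{ex:index} the prior, the number of indices and the bounded link are arbitrary, and the second moment of $L$ may grow exponentially.

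\begin{remark}
When $N^{-1}\log L$ concentrates around a positive limit above $\lambda_c$, as in \citet{EKJ}, the failure of contiguity becomes strong detection. Conditions (M1) and (M2) do not address this concentration. We make no claim at $\lambda=\lambda_*$.
\end{remark}

\section{Proof of the low-degree approximation}\label{sec:approx}

In this section $C$ denotes a constant that depends only on $\varrho$ and may change from line to line.

\subsection{Approximating a test in $L^4$}

A noisy test $\T h$ is exponentially close in $L^2$ to a function $s$ of low degree. This controls $\T h-s$ under $\P$ wherever $L\le e^{cD}$. On the remaining set we need a bound on $\E_\P s^2$. By \eqref{eq:pair} such a bound is available if $s^2$ is bounded in $L^2$. Orthogonal projection need not give this, so we construct a different approximant.

\begin{proposition}\label{prop:approx}
There is $\theta=\theta(\varrho)\in(0,1)$ with the following property. For every bounded real $h$ and every integer $k\ge0$, there is a real function $s$ of degree at most $k$, bounded in the product setting, such that
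\[
\|\T h-s\|_4\le\frac{\theta^{k+1}}{1-\theta}\,\|h\|_4 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c=\min\{\frac14\log(1/\theta),\log(1/\varrho)\}$ and $\mathcal G=\{L\le e^{cD}\}$. Given a bounded $h$, apply Proposition~\ref{prop:approx} with $k=\lfloor D/2\rfloor$. Then
\[
\|\T h-s\|_4\le Ce^{-2cD}\|h\|_4,\qquad\|s\|_4\le C\|h\|_4 .
\]
The first bound gives
\begin{equation}\label{eq:good}
\E_\P\big[|\T h-s|\,\one_{\mathcal G}\big]\le e^{cD}\|\T h-s\|_1\le Ce^{-cD}\|h\|_4 .
\end{equation}
Since $s^2$ has degree at most $D$, the second gives
\begin{equation}\label{eq:square}
\E_\P\,s^2=\langle L^{\le D},s^2\rangle\le A\|s\|_4^2\le CA\|h\|_4^2 .
\end{equation}

Take $h=\one_F$. As $0\le\T h\le1$ and $A\ge1$,
\[
\widetilde\P(F)=\E_\P\T h\le\epsilon+\E_\P|s|+\E_\P\big[|\T h-s|\one_{\mathcal G}\big]\le\epsilon+C\sqrt A\,\|h\|_4 .
\]
This is \eqref{eq:main2}.

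Now let $|h|\le1$. By \eqref{eq:commute} and \eqref{eq:pair},
\[
\langle\widetilde L-\widetilde L^{\le D},h\rangle=\langle L-L^{\le D},\T h\rangle
=\E_\P[\T h-s]-\langle L^{\le D},\T h-s\rangle .
\]
The last term is at most $CAe^{-2cD}$ in absolute value. In the first term, the contribution of $\mathcal G$ is bounded by \eqref{eq:good}. By Cauchy--Schwarz and \eqref{eq:square}, the contribution of the complement is at most $\sqrt\epsilon\,(2+2\E_\P s^2)^{1/2}\le C\sqrt{A\epsilon}$. Taking the supremum over $h$ proves \eqref{eq:main1} for $d=D$. For $d<D$, add $\|\widetilde L^{\le D}-\widetilde L^{\le d}\|_2\le A\varrho^{d+1}$, which follows from \eqref{eq:commute}.
\end{proof}

\subsection{Construction of the approximant}

For complex $w$, set
\[
\Phi(w)=\sum_{i\ge0}w^i\,\Pi_i\T h .
\]
Then $\Phi(1)=\T h$, and the Taylor coefficients of $\Phi$ at zero have increasing degrees. The following lemma is proved in the next section.

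\begin{lemma}\label{lem:complex}
There is $\eta=\eta(\varrho)>0$ such that $\Phi$ is a holomorphic $L^2$-valued function on $\Omega=\{w:\mathrm{dist}(w,[0,1])<\eta\}$, and $\|\Phi(w)\|_4\le\|h\|_4$ for all $w\in\Omega$.
\end{lemma}

The passage from such a bound to polynomial approximation follows a line of work on holomorphic semigroups and on inequalities on the discrete cube \citep{Pisier,MN,EI}.

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Let $\varphi$ be the conformal map from the unit disc onto $\Omega$ with $\varphi(0)=0$ and $\varphi'(0)>0$. Since $\Omega$ is symmetric about the real axis, $\varphi$ has real Taylor coefficients and $\theta=\varphi^{-1}(1)$ lies in $(0,1)$. Expand
\[
\Phi(\varphi(\zeta))=\sum_{i\ge0}s_i\,\zeta^i .
\]
Because $\varphi(0)=0$, the coefficient $s_i$ is a real linear combination of $\Pi_0\T h,\dots,\Pi_i\T h$. So it has degree at most $i$, and it is bounded in the product setting. Cauchy's formula on circles of radius tending to one, together with Minkowski's inequality and Lemma~\ref{lem:complex}, gives $\|s_i\|_4\le\|h\|_4$. Since $\T h=\sum_is_i\theta^i$, the function $s=\sum_{i\le k}s_i\theta^i$ has the required properties.
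\end{proof}

\section{Proof of the complex contraction}\label{sec:complex}

\subsection{The Gaussian setting}

Here $\Phi(w)=U_{\varrho w}h$, where $U_z=\sum_iz^i\Pi_i$ is the Hermite semigroup. This is holomorphic in $L^2$ for $|\varrho w|<1$. By the complex hypercontractivity theorem \citep{Weissler,Epperson}, $U_z$ is a contraction of $L^4$ in every dimension whenever
\[
|z-\mathrm i/\sqrt3|\le2/\sqrt3\qquad\text{and}\qquad|z+\mathrm i/\sqrt3|\le2/\sqrt3 .
\]
The interior of this region lies in the unit disc and contains $[0,\varrho]$. Lemma~\ref{lem:complex} follows in this case.

\subsection{The product setting}

Now $\Phi$ is a polynomial in $w$. It is obtained by applying to $h$ the tensor product of the operators $(E_j+w(I-E_j))\T_j$. By Fubini's theorem, it suffices to show that each factor is a contraction between the complex $L^4$ spaces.

Fix one coordinate, and let $(Y,\widetilde Y)$ be its input and output under the null. For a complex function $h\in L^4$, write
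\[
h(\widetilde Y)=a+F,\qquad \E F=0,\qquad G=\E[F\mid Y],\qquad V=F-G .
\]
We have to prove that
\begin{equation}\label{eq:goal}
\E|a+wG|^4\le\E|a+F|^4\qquad\text{for }w\in\Omega .
\end{equation}
For $w\in[0,1]$ this is Jensen's inequality. We will show that the Jensen gap
\[
J=\E|a+F|^4-\E|a+G|^4
\]
is large enough to absorb a small complex perturbation of $w$.

\paragraph{Step 1: a lower bound on the gap.}
For complex numbers $\alpha,\beta$, put $u=2\,\mathrm{Re}(\bar\alpha\beta)+|\beta|^2$. Then
\begin{equation}\label{eq:expand}
|\alpha+\beta|^4-|\alpha|^4-4|\alpha|^2\mathrm{Re}(\bar\alpha\beta)=2|\alpha|^2|\beta|^2+u^2 .
\end{equation}
Since $|\beta|^4\le2u^2+8|\alpha|^2|\beta|^2$, the right side is at least $|\alpha|^2|\beta|^2+|\beta|^4/8$. Take $\alpha=a+G$ and $\beta=V$. The linear term has mean zero because $\E[V\mid Y]=0$. Therefore
\begin{equation}\label{eq:gap}
J\ge\E\big[|a+G|^2|V|^2\big]+\tfrac18\|V\|_4^4 .
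\end{equation}

\paragraph{Step 2: the residual $V$ controls $F$.}
Let $\delta=1-\varrho^2$. The best predictor of $\psi(\widetilde Y)$ given $Y$ is its conditional expectation. So the bound on the maximal correlation gives, for any square-integrable $\psi$ and $\chi$,
\begin{equation}\label{eq:maxcorr}
\E|\psi(\widetilde Y)-\chi(Y)|^2\ge\delta\Var\psi(\widetilde Y).
\end{equation}
Applied to $F$ and $G$, this gives $\delta\|F\|_2^2\le\|V\|_2^2$. Next apply \eqref{eq:maxcorr} to $F|F|$ and $G|G|$. We have $\big|F|F|-G|G|\big|\le(|F|+|G|)|V|$, $\|G\|_4\le\|F\|_4$ and $\Var(F|F|)\ge\|F\|_4^4-\|F\|_2^4$. Hence
\[
\delta\|F\|_4^4\le4\|V\|_4^2\|F\|_4^2+\delta\|F\|_2^4\le5\|V\|_4^2\|F\|_4^2 ,
\]
that is, $\delta\|F\|_4^2\le5\|V\|_4^2$. With \eqref{eq:gap} we get $\|F\|_4^4\le200\,\delta^{-2}J$. Using $|a|^2\le2|a+G|^2+2|G|^2$, we also get
\[
\delta|a|^2\|F\|_2^2\le|a|^2\|V\|_2^2\le2\E\big[|a+G|^2|V|^2\big]+2\|F\|_4^2\|V\|_4^2\le82\,\delta^{-1}J .
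\]
Adding the two estimates,
\begin{equation}\label{eq:control}
\mathcal E:=|a|^2\|F\|_2^2+\|F\|_4^4\le282\,\delta^{-2}J .
\end{equation}

\paragraph{Step 3: the perturbation.}
Apply \eqref{eq:expand} with $\alpha=a$ and $\beta=wG$, and recall that $\E G=0$. It shows that $\E|a+wG|^4-|a|^4$ is a polynomial of degree at most four in the real and imaginary parts of $w$. Its coefficients are bounded by an absolute constant times $\E[|a|^2|G|^2+|a||G|^3+|G|^4]\le2\mathcal E$. On $|w|\le2$ it is therefore Lipschitz with constant $C_0\mathcal E$, where $C_0$ is absolute.

Let $|w-t|<\eta\le1$ with $t\in[0,1]$. By convexity and Jensen's inequality, $\E|a+tG|^4\le\E|a+G|^4$. Thus
\[
\E|a+wG|^4\le\E|a+G|^4+C_0\eta\,\mathcal E .
\]
By \eqref{eq:control}, the last term is at most $J$ if $\eta\le\delta^2/(282\,C_0)$. This proves \eqref{eq:goal}, and with it Lemma~\ref{lem:complex}. \qed

\section{Overlaps and the region of contiguity}\label{sec:overlap}

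\subsection{From overlaps to low-degree norms}

In all three kinds of models,
\begin{equation}\label{eq:LD}
\|\Pi_kL\|_2^2\le\frac{\E\,\Lambda(x,x')^k}{k!}.
\end{equation}
This is known \citep{KWB,Kunisky}, and we recall the reason. In case (G), the Hermite expansion gives equality. In cases (S) and (B), let $\ell_{x,j}$ be the density of the $j$th coordinate and put $u_j=\langle\ell_{x,j}-1,\ell_{x',j}-1\rangle$. Then $\Lambda=\sum_ju_j$ and $\|\Pi_kL\|_2^2=\sum_{|J|=k}\E\prod_{j\in J}u_j$. Every monomial in the $u_j$ is a positive semidefinite kernel in $(x,x')$, so it has nonnegative mean. Expanding $\Lambda^k$ and discarding the monomials with a repeated index gives \eqref{eq:LD}.

\begin{proof}[Proof of Corollary~\ref{cor:mixture}]
By \eqref{eq:LD}, the hypotheses of Corollary~\ref{cor:general} hold at $\lambda'$. In case (G), the Gaussian noise with $\varrho=\sqrt{\lambda/\lambda'}$ maps $\P_{\lambda'}$ to $\P_\lambda$. In case (B), so does resampling with the same $\varrho$.

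In case (S), keep each of the $\lfloor\lambda'N\rfloor$ samples with a fixed probability in $(\lambda/\lambda',1)$ and erase it otherwise. Given the set $I$ of retained samples, $\widetilde L$ is the LR $L_I$ of these samples, and $\widetilde L^{\le d}=L_I^{\le d}$. With probability tending to one, $|I|\ge n=\lfloor\lambda N\rfloor$. In that case, conditional expectation given $n$ of the retained samples maps $L_I-L_I^{\le d}$ to the corresponding difference for $n$ samples, and it contracts $L^1$. This proves \eqref{eq:L1}. Contiguity follows from \eqref{eq:L1}, since $L^{\le d}$ is bounded in $L^2$.
\end{proof}

\subsection{Mean-field models}

\begin{lemma}\label{lem:local}
In a mean-field model with $\lambda<\lambda_s$, there is $\kappa>0$ such that $\sum_{k\le\kappa N}\E|\Lambda|^k/k!=O(1)$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $\lambda\|B\|_{\rm op}+4\eta<1$. Apply Bernstein's inequality in each direction of a fine finite net of the unit sphere. It gives $t_0>0$ and $C$ such that, for large $N$,
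\[
\Pr(|R|\ge t)\le Ce^{-(1-\eta)Nt^2/2}\qquad\text{for }0\le t\le t_0 .
\]
Let $\mathcal H$ be the event that $|R|\le t_0$ and the inequality in (M2) holds. On $\mathcal H$ we have $|\Lambda|\le(1-2\eta)N|R|^2/2+O(1)$, so $\E[e^{|\Lambda|}\one_{\mathcal H}]=O(1)$. The complement has probability at most $Ce^{-c'N}$ for some $c'>0$. By (M1), for $\kappa\le K$ its contribution to the sum is at most
\[
Ce^{-c'N}\sum_{k\le\kappa N}\frac{(KN)^k}{k!}\le Ce^{-c'N}(eK/\kappa)^{\kappa N}.
\]
This is bounded when $\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
If $\lambda<\lambda_*$, choose $\lambda'\in(\lambda,\lambda_*)$. Lemma~\ref{lem:local} and the definition of $\lambda_c$ give \eqref{eq:hyp} with $D=\lfloor\kappa N\rfloor$, and Corollary~\ref{cor:mixture} applies.

For any $\lambda$, we have $\E_{\P_\lambda}L=\|L\|_2^2\le\E e^\Lambda\le e^{KN}$. So $\P_\lambda(\log L>KN+t)\le e^{-t}$, and $\E_{\P_\lambda}(\log L)_+^2=O(N^2)$. If $\lambda>\lambda_c$, then $\E_{\P_\lambda}(\log L)_+$ is at least a constant times $N$ along a subsequence. The Paley--Zygmund inequality gives $\P_\lambda(\log L\ge\eta N)\ge\eta$ for some $\eta>0$. The same event has null probability at most $e^{-\eta N}$.
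\end{proof}

\subsection{Verification of the examples}

Write $W_{ij}=x_i^\top\Theta x_j$, and define $W'_{ij}$ similarly. For the symmetric matrix in Example~\ref{ex:matrix}, and in Example~\ref{ex:graph},
\[
\Lambda=\frac\lambda N\sum_{i<j}W_{ij}W'_{ij}=\frac{\lambda N}2\tr(\Theta R\Theta R^\top)-\frac\lambda{2N}\sum_iW_{ii}W'_{ii}.
\]
The last sum is handled by Hoeffding's inequality, since $\E W_{ii}=\tr\Theta$. For the rectangular matrix, take
\[
R=\Big(\frac{\langle u,u'\rangle}{N\sqrt a},\ \frac{\langle v,v'\rangle}{N\sqrt{1-a}}\Big),
\]
so that $\Lambda=\lambda N\sqrt{a(1-a)}\,R_1R_2$. For the tensor, $\Lambda=\lambda NR^k$. Conditions (M1) and (M2) follow in each case.

In Example~\ref{ex:index}, put $\widehat R=U_x^\top U_{x'}$, so that $\|\widehat R\|_{\rm op}\le1$. The Hermite coefficients of $f(\cdot,t)-1$ of orders zero and one vanish. Mehler's formula therefore gives
\[
\Big|\frac\Lambda n-\frac12\langle\widehat R,B\widehat R\rangle\Big|\le\|f\|_2^2\,\|\widehat R\|_{\rm op}^3 .
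\]
This implies (M1). Moreover $\widehat R=(x^\top x/N)^{-1/2}R\,(x'^\top x'/N)^{-1/2}$. Outside an exponentially unlikely event, both Gram matrices are as close to $I$ as we wish, and $R$ is as close to zero. This implies (M2).

\section{Proof of LR fluctuations}\label{sec:clt}

By \eqref{eq:L1}, it remains to find the limit law of $L^{\le d}$ for fixed $d$. We use the method of moments on the coefficients of a formal logarithm. These coefficients play the part of the cycle counts in small subgraph conditioning \citep{Janson}.

\subsection{Joint moments of the projections}

Define the formal power series $L(z)=\sum_kz^k\Pi_kL$ and
\[
\psi(t)=-\tfrac12\log\det(I-t\lambda B)-t\lambda b-t^2\lambda^2v=\sum_{j\ge1}\gamma_jt^j .
\]

\begin{lemma}\label{lem:moments}
In the models of Theorem~\ref{thm:clt}, for every $k$, coefficient by coefficient,
\begin{equation}\label{eq:moments}
\E_\Q\prod_{l=1}^kL(z_l)\longrightarrow\prod_{l<l'}\exp\psi(z_lz_{l'}).
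\end{equation}
\end{lemma}

\begin{proof}
Let $x^1,\dots,x^k$ be independent draws from the prior, with overlaps $R_{ll'}$ and $\Lambda_{ll'}$. The vectors $\sqrt NR_{ll'}$, $l<l'$, are normalized sums of bounded independent terms. They are uncorrelated, because $\Gamma_i$ is centered in each argument. They therefore converge jointly, with all moments, to independent standard Gaussian vectors $\xi_{ll'}$. By (M1) and (M2), the $\Lambda_{ll'}$ converge in the same sense to $\frac\lambda2\langle\xi_{ll'},B\xi_{ll'}\rangle-\lambda b$. Hence
\[
\E\exp\sum_{l<l'}\big(z_lz_{l'}\Lambda_{ll'}-\lambda^2v\,z_l^2z_{l'}^2\big)
\]
converges coefficientwise to the right side of \eqref{eq:moments}. In case (G), this expression equals the left side of \eqref{eq:moments}, and we are done.

In the other two cases $L(z)=\E_x\prod_j(1+z(\ell_{x,j}-1))$. For $S\subset\{1,\dots,k\}$ put
\[
u_{S,j}=\int\prod_{l\in S}(\ell_{x^l,j}-1)\,\rmd q_j,\qquad U_j=\sum_{|S|\ge2}u_{S,j}\prod_{l\in S}z_l .
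\]
The left side of \eqref{eq:moments} is then $\E\exp\sum_j\log(1+U_j)$. It suffices to show that each coefficient of
\begin{equation}\label{eq:remainder}
\sum_j\log(1+U_j)-\sum_{l<l'}\big(z_lz_{l'}\Lambda_{ll'}-\lambda^2v\,z_l^2z_{l'}^2\big)
\end{equation}
tends to zero with all its moments.

\emph{Example~\ref{ex:index}.} Let $|S|=r$. The number $u_{S,j}$ is the expectation of $\prod_{l\in S}(f(g_l,t)-1)$, where the $g_l$ are jointly Gaussian, each is standard, and the cross-covariances are $\widehat R_{ll'}$. Since $f$ is bounded, this is a smooth function of the cross-covariances near zero. By Gaussian integration by parts, each derivative at zero is indexed by a multigraph on $S$. It is a contraction of Hermite coefficients of $f-1$ whose orders are the vertex degrees. It vanishes unless every degree is at least two, which requires at least $r$ edges. Thus
\[
|u_{S,j}|\le C\max_{l\ne l'}\|\widehat R_{ll'}\|^r .
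\]
Away from zero this bound holds simply because $f$ is bounded. Every moment norm of $nu_{S,j}$ is therefore $O(N^{1-r/2})$. The linear terms with $r\ge3$ vanish in the limit. So do all nonlinear terms of the logarithm, since each carries a further factor $1/n$.

\emph{Example~\ref{ex:graph}.} Let $\Delta=Np(1-p)$. The $r$th moment of a standardized Bernoulli variable is at most $(p(1-p))^{1-r/2}$ in absolute value. For the coordinate indexed by the pair $i<j$ and for $|S|=r$, this gives
\[
u_{S,ij}=\frac{\beta_r}N\prod_{l\in S}W^l_{ij},\qquad\beta_2=\lambda,\qquad|\beta_r|\le\lambda^{r/2}\Delta^{1-r/2}.
\]
The product is a fixed bilinear form in the bounded, centered, independent tensors $\bigotimes_{l\in S}x_i^l$. So $N^{-1}\sum_{i<j}\prod_{l\in S}W^l_{ij}$ has bounded moments. As $\beta_r\to0$ for $r\ge3$, only pairs survive in the linear term.

For the quadratic term, the sums $\sum_{i<j}u_{S,ij}u_{S',ij}$ are bounded. They tend to zero if $|S|\ge3$ or $|S'|\ge3$. For two pairs, the law of large numbers gives the limit zero if $S\ne S'$, because some replica appears only once. If $S=S'$, the limit is $\frac{\lambda^2}2(\E W_{12}^2)^2=2\lambda^2v$. Terms of the logarithm of order three or more are $O(1/N)$. This proves the claim about \eqref{eq:remainder}.
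\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Write $\log L(z)=\sum_{j\ge1}C_jz^j$ as a formal series. Each $C_j$ is a polynomial in $\Pi_1L,\dots,\Pi_jL$, and each $\Pi_kL$ is a polynomial in $C_1,\dots,C_k$. By Lemma~\ref{lem:moments}, every joint moment of the $C_j$ under $\Q$ converges to a universal polynomial in $\gamma_1,\gamma_2,\dots$.

To evaluate these polynomials, suppose first that all $\gamma_j\ge0$. With independent standard Gaussians $\xi_j$, set
\[
\mathcal L(z)=\exp\sum_{j\ge1}\Big(\sqrt{\gamma_j}\,\xi_jz^j-\tfrac12\gamma_jz^{2j}\Big).
\]
Then $\E\prod_l\mathcal L(z_l)$ is exactly the right side of \eqref{eq:moments}. The limiting moments of the $C_j$ are thus those of independent Gaussians with variances $\gamma_j$. In particular, the polynomial giving $\lim\Var C_j$ equals $\gamma_j$ on the nonnegative orthant, and hence everywhere. A limit of variances is nonnegative, so our $\gamma_j$ are indeed nonnegative.

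Gaussian laws are determined by their moments. It follows that $L^{\le d}$ converges in law to the Taylor polynomial of $\mathcal L$ of order $d$, evaluated at $z=1$. The series $\psi$ has radius of convergence $\lambda_s/\lambda>1$. So $\mathcal L$ is almost surely analytic on a disc of radius greater than one, and its Taylor polynomials at $z=1$ converge to $\mathcal L(1)$. Together with \eqref{eq:L1}, this shows that $L\rightsquigarrow\mathcal L(1)$ under $\Q$. Finally, $\log\mathcal L(1)\sim\normal(-\sigma^2/2,\sigma^2)$, where $\sigma^2=\psi(1)$.

The limit $\mathcal L(1)$ is positive and has mean one. Le Cam's first and third lemmas \citep[Chapter 6]{vdV} give mutual contiguity and the limit under $\P_\lambda$. Since $L$ is uniformly integrable,
\[
\mathsf{err}^*(\lambda)=\E_\Q\min(L,1)\longrightarrow\E\min(\mathcal L(1),1)=\mathsf{erfc}(\sigma/\sqrt8).
\]

It remains to treat $\lambda>\lambda_*$. If $\lambda_*=\lambda_c$, Theorem~\ref{thm:threshold} applies. Otherwise $\lambda_*=\lambda_s<\infty$. All the $\gamma_j$ are nonnegative, and $\gamma_j\ge(\lambda/\lambda_s)^j/(2j)$ for even $j\ge4$. So $\sigma\to\infty$ as $\lambda\uparrow\lambda_s$. Since $\mathsf{err}^*$ is nonincreasing in $\lambda$, it tends to zero for every $\lambda\ge\lambda_s$, and contiguity fails.
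\end{proof}

\section{When the hypotheses are dropped}\label{sec:sharp}

Both examples below use the uniform null on $\{0,1\}^M$.

\paragraph{The noise is needed.}
Split the coordinates into $k\approx\log M$ blocks of nearly equal size. Let $\P$ be uniform on the strings that have even parity in every block. Then $L^{\le D}=1$ for some $D$ of order $M/\log M$, and $\KL=k\log2=o(D)$. Yet $\P$ is supported on a set of null probability $2^{-k}\to0$.

\paragraph{The condition $o(D)$ cannot be relaxed to $O(D)$.}
By the Gilbert--Varshamov bound, there are linear codes of rate $1/2$ whose dual distance exceeds $\kappa M$, for a constant $\kappa>0$. Let $\P$ be uniform on such a code. Then $L^{\le\kappa M}=1$ and $\KL=\frac M2\log2$. Flip each bit with probability $1/20$, a noise of entropy below $0.29$ bits per coordinate. The resulting law is concentrated on at most $2^{0.8M}$ strings, so it is asymptotically singular to the null.

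\section{Conclusion}

Against a product null and after a little noise, the LR agrees with its low-degree part, unless it was exponentially large in the degree with non-negligible probability. This reduces contiguity to a local calculation of overlaps and a bound on the free energy at leading order. It also shows that the picture found by \citet{EKJ} for the spiked Wigner model is shared by mean-field models in general.

Several questions are left open. We have not optimized $c(\varrho)$, whose behavior as $\varrho\to1$ governs how close to a threshold the method can reach. Lowering the signal strength under additive non-Gaussian noise is not in general a $\varrho$-noise, so such models need a further comparison. Finally, the belief that detection is computationally intractable between $\lambda_c$ and $\lambda_s$ remains unproved.

\end{document}
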